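# A sharp condition for regularity in the relaxed axisymmetric neo-Hookean problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barchiesi, Henao, Mora-Corral and Rodiac introduced an explicit extension $F$ of the neo-Hookean energy $E=\int |Du|^2+H(\det Du)$. They proved that $F$ has an axisymmetric minimizer, and that this minimizer solves the original problem if it is regular. They conjectured that $F$ has a regular minimizer, and that $F$ is the relaxation of $E$. We decide both conjectures for every $H$: each holds for all data if and only if $\int_0^1\log(1+H(t))\,dt=\infty$. Under this condition $E$ attains its minimum in the regular class. For every $H$ we also give an explicit functional that improves on $F$.

## 1. Introduction

### Setting

We use the setting of [1]. The function $H:(0,\infty)\to[0,\infty)$ is convex, with $H(t)\to\infty$ as $t\to0$ and $H(t)/t\to\infty$ as $t\to\infty$. A map is *axisymmetric* if
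$$u(r\cos\theta,r\sin\theta,z)=(v_1\cos\theta,\ v_1\sin\theta,\ v_2),\qquad v=v(r,z),\quad v_1\ge0 .$$
*Data* consist of smooth bounded axisymmetric domains $\Omega\Subset\widetilde\Omega\subset\mathbb R^3$ and an axisymmetric orientation-preserving $C^1$ diffeomorphism $b$ defined on the closure of $\widetilde\Omega$. Put $\widetilde\Omega_b=b(\widetilde\Omega)$, $J_u=\det Du$, and
$$E(u)=E(u;\Omega)=\int_\Omega |Du|^2+H(J_u)\,dx .$$

Let $\mathcal A_s$ be the set of axisymmetric, a.e. injective $u\in H^1(\widetilde\Omega;\mathbb R^3)$ with $J_u>0$ a.e., $u=b$ outside $\Omega$, and $E(u)\le E(b)$. A map is *regular* if it satisfies the divergence identities
$$\mathcal E_u(\phi,g):=\int_{\widetilde\Omega} g(u)\cdot(\operatorname{cof}Du\,\nabla\phi)+\phi\,(\operatorname{div}g)(u)\,J_u\,dx=0$$
for all $\phi\in C^1_c(\widetilde\Omega)$ and $g\in C^1_c(\mathbb R^3;\mathbb R^3)$. The regular maps in $\mathcal A_s$ form the class $\mathcal A_s^r$. On its weak $H^1$ closure $\overline{\mathcal A_s^r}$, the relaxed energy is
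$$E_{\rm rel}(u)=\inf\{\liminf E(u_k):u_k\in\mathcal A_s^r,\ u_k\rightharpoonup u\}.$$
Finally, $\mathcal B$ consists of the $u\in\mathcal A_s$ whose geometric image is $\widetilde\Omega_b$ up to a null set and for which $u_1^{-1},u_2^{-1}\in W^{1,1}(\widetilde\Omega_b)$ and $u_3^{-1}\in BV(\widetilde\Omega_b)$. On $\mathcal B$,
$$F(u)=E(u)+2|D^su_3^{-1}|(\widetilde\Omega_b).$$

### Previous results

Conti and De Lellis [5] showed that weak limits of regular maps need not be regular. Henao and Rodiac [7] obtained regular minimizers for domains away from the axis.

The main theorem of [1] states that $F$ has a minimizer in $\mathcal B$, and that this minimizer minimizes $E$ in $\mathcal A_s^r$ *if it belongs to $\mathcal A_s^r$*. It was extended to maps without symmetry in [3]. Two conjectures accompany it.

- **(C1)** $E_{\rm rel}=F$ on $\overline{\mathcal A_s^r}$, at least for suitable $H$ [1, §6].
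- **(C2)** $F$ attains its minimum in $\mathcal A_s^r$ [2, §1].

Equality in (C1) was proved at the Conti–De Lellis map in [2].

Doležalová, Hencl and Malý [6] proved that weak limits of *homeomorphisms* satisfy condition INV when $\int J^{-2}$ is bounded. This suggested that such growth of $H$ might restore compactness of the regular class [3, §1]. Kalayanamit [8] showed that minimizers satisfying INV have a Sobolev inverse.

Most recently, [4] found a Lavrentiev gap for $E$ between the regular class and its closure. It assumes $H\lesssim t^{-\alpha}$ at $0$ with $\alpha<1/3$, and $H\lesssim t^\beta$ at infinity with $\beta<3/2$. That gap is the one $F$ is designed to remove. To my knowledge, (C1) and (C2) have remained open.

### New results

Consider the condition
$$\int_0^1\log\big(1+H(t)\big)\,dt=\infty. \tag{$\star$}$$
It holds if $H(t)\ge e^{c/t}$ near $0$. It fails if $H$ behaves near $0$ like $-\log t$, like any negative power of $t$, or like $\exp(t^{-\gamma})$ with $\gamma<1$.

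**Theorem 1 (existence).** Assume $(\star)$. Then, for all data, $\mathcal B=\overline{\mathcal A_s^r}=\mathcal A_s^r$. Hence every minimizer of $F$ is regular, and $E$ attains its minimum in $\mathcal A_s^r$. Every map in $\mathcal A_s$, restricted to the complement of the axis, is a homeomorphism onto its image.

**Theorem 2 (sharpness).** Assume that $(\star)$ fails.

(a) For every $\delta>0$ there are $C^\infty$ data, with $\Omega$ a ball from which four solid tori have been removed, such that
$$\min_{\mathcal B}F\le\min_{\overline{\mathcal A_s^r}}F<\delta,\qquad \inf_{\mathcal A_s^r}E>8\pi-\delta .$$
For small $\delta$, therefore, no minimizer of $F$ in either class is regular.

(b) Take any data with $\Omega$ meeting the axis. After changing $b$ inside $\Omega$, which only affects the bound $E(u)\le E(b)$, there is $w\in\overline{\mathcal A_s^r}$ with $E_{\rm rel}(w)>F(w)$.

(c) There are $C^\infty$ data for which $\min_{\mathcal B}F$ is strictly smaller than the infimum of $E$ over all regular maps with $J>0$ a.e. that equal $b$ outside $\Omega$, axisymmetric or not. Thus the functional of [3] can also fail to have a regular minimizer.

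**Corollary.** Each of the following statements, asserted for all data, is equivalent to $(\star)$: conjecture (C1); conjecture (C2); the equality $\min_{\mathcal B}F=\inf_{\mathcal A_s^r}E$; weak closedness of $\mathcal A_s^r$.

In particular, no power law restores compactness of the regular class, in contrast with the result of [6] for homeomorphisms.

The functional $F$ charges for the area of a singular surface, but not for reaching that surface from the axis. In Section 4 we define $R_u(z)$, the largest distance from the axis of the singular surface belonging to the level $x_3=z$. Put
$$G(u)=E(u)+4\pi\int_{\mathbb R}R_u(z)^2\,dz,\qquad F^\sharp=\max\{F,G\}.$$

**Theorem 3 (a better functional).** For every $H$ and all data, $F^\sharp$ is weakly sequentially lower semicontinuous on $\mathcal B$ and has a minimizer there. It equals $E$ on $\mathcal A_s^r$, so a regular minimizer of $F^\sharp$ minimizes $E$ in $\mathcal A_s^r$. Moreover, $F\le F^\sharp\le E_{\rm rel}$ on $\overline{\mathcal A_s^r}$. For the data of Theorem 2(a), $\min_{\mathcal B}F^\sharp>8\pi-\delta$.

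When $(\star)$ fails, we do not decide whether $E$ always attains its infimum in $\mathcal A_s^r$. Theorem 2 shows that this cannot be proved through regularity of minimizers of $F$. We also do not claim that $F^\sharp=E_{\rm rel}$.

## 2. Preliminaries

Let $\Pi=\{(r,z):r>0\}$. Let $M,M_b\subset\Pi$ be the meridian sections of $\widetilde\Omega$ and $\widetilde\Omega_b$. In the target, $s$ denotes the distance to the axis. We use the following results of [1].

- **(F1)** [1, §§2.6–2.7] If $u\in\mathcal A_s$, then $v\in H^1_{\rm loc}(M)$ is continuous and a.e. injective, and $J_u=(v_1/r)\det Dv$. Also $\mathcal E_u(\phi,g)=0$ whenever $\phi$ is supported away from the axis.
- **(F2)** [1, §2.7, Prop. 3.1] The class $\mathcal A_s$ is weakly sequentially compact. If $u_k\rightharpoonup u$ in $\mathcal A_s$, then $J_{u_k}\rightharpoonup J_u$ in $L^1$, and $u_k\to u$ locally uniformly away from the axis.
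- **(F3)** [1, Prop. 4.12, Thm. 5.1, §6] We have $\overline{\mathcal A_s^r}\subset\mathcal B$, and $F=E$ on $\mathcal A_s^r$. The sublevel sets of $F$ in $\mathcal B$ are weakly sequentially compact.
- **(F4)** [1, Lemma 5.2] If $u\in\mathcal B$, then $\mathcal E_u(\phi,g)=-\langle D^s(\phi\circ u^{-1}),g\rangle$. In particular, $u$ is regular if $u^{-1}\in W^{1,1}$.

Since $|Du|^2=|Dv|^2+v_1^2/r^2$, horizontal discs in $\widetilde\Omega$ satisfy, for a.e. $z$,
$$\int_{\{x_3=z,\ r<\rho\}}|Du|^2\,d\mathcal H^2\ \ge\ 2\pi\int_0^\rho|\partial_r(v_1^2)|\,dr. \tag{1}$$
If the left side is finite, then $v_1(0+,z)$ exists and $\int_0^\rho v_1^2\,dr/r<\infty$. Hence
$$v_1(0+,z)=0\quad\text{for a.e. }z\text{ with }(0,0,z)\in\widetilde\Omega. \tag{2}$$

Choose $t_0\in(0,1)$ such that $H$ is strictly decreasing on $(0,t_0]$. For large $n$, define $\tau_n\in(0,t_0)$ by $H(\tau_n)=e^n$. The sequence $\tau_n$ decreases to $0$, and the layer-cake formula gives
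$$(\star)\iff\sum_n\tau_n=\infty. \tag{3}$$

Finally, $E(b)$ can be made arbitrarily large without changing $b$ outside $\Omega$. It suffices to precompose $b$ with a smooth axisymmetric diffeomorphism of large Dirichlet energy, supported in a small solid torus in $\Omega$. We call this *raising the energy bound*.

## 3. Proof of Theorem 1

Assume $(\star)$ and let $u\in\mathcal A_s$. The first two lemmas give an $H^1$ counterpart of the planar injectivity results for $W^{1,p}$, $p>2$, in [9].

**Lemma 4.** Let $D\Subset M$ be an open disc. Then $v$ is not constant on any continuum $K\subset D$ with more than one point.

*Proof.* Suppose that $v(K)=\{y\}$. Put $\rho=|v-y|$ and
$$D_n=\{x\in D:e^{-n-1}<\rho(x)<e^{-n}\}.$$
By a.e. injectivity, $\rho>0$ a.e. The projection of $K$ onto one of the coordinate axes contains an interval. On a.e. chord of $D$ lying over that interval, $\rho$ is absolutely continuous, vanishes somewhere, and is not identically zero. So, on a family of these chords of positive measure, $\rho$ runs from $0$ to a fixed positive number. By Fubini's theorem,
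$$\int_{D_n}|\nabla\rho|\ge c\,e^{-n}\qquad\text{for large }n.$$
The Cauchy–Schwarz inequality gives
$$\beta_n:=\frac{e^{-2n}}{|D_n|}\le C\int_{D_n}|Dv|^2 .$$
The sets $D_n$ are disjoint, so $\sum\beta_n<\infty$.

On $D$ we have $J_u\le C\det Dv$. By the area formula and a.e. injectivity, the mean of $J_u$ over $D_n$ is at most $C_1\beta_n$. For large $n$, Jensen's inequality and the monotonicity of $H$ near $0$ give
$$H(C_1\beta_n)\le\frac1{|D_n|}\int_DH(J_u)\le C\beta_ne^{2n}\le e^{2n}.$$
Thus $\tau_{2n}\le C_1\beta_n$. Since $\tau_n$ is decreasing, $\sum\tau_n<\infty$, contradicting (3). ∎

**Lemma 5.** The map $v$ is open and injective, and $v(M)\subset\Pi$.

*Proof.* We use the classical degree argument for light maps. Let $x_0\in M$ and $y=v(x_0)$. By Lemma 4, the intersection of $v^{-1}(y)$ with a small closed disc about $x_0$ is compact and totally disconnected. Hence $x_0$ has arbitrarily small open neighbourhoods $U$ with $y\notin v(\partial U)$.

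Let $\psi\ge0$ be continuous and supported sufficiently near $y$, with $\int\psi=1$ and $\psi(y)>0$. Then
$$\deg(v,U,y)=\int_U\psi(v)\det Dv>0 .$$
The formula follows by mollification, since $v$ is continuous and in $H^1$ near $\overline U$. So $v(U)$ contains a neighbourhood of $y$, and $v$ is open.

If $y$ had two preimages, two disjoint such neighbourhoods would give $\int_M\psi(v)\det Dv\ge2$. The area formula and a.e. injectivity bound this integral by $1$. So $v$ is injective. Finally, openness and $v_1\ge0$ imply $v_1>0$. ∎

Now let $u\in\mathcal B$ and $\zeta=u_3^{-1}$. By (F3) and (F4), Theorem 1 follows once we show that $D^s\zeta=0$.

The axis is $\mathcal H^2$-null, so $|D\zeta|$ does not charge it. Next, let $g$ be compactly supported in the open set generated by rotating $v(M)\cap M_b$. By Lemma 5, we can choose $\phi$ supported away from the axis and equal to $x_3$ near $u^{-1}(\operatorname{supp}g)$. Then (F1) and (F4) give $\langle D^s\zeta,g\rangle=0$.

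It remains to consider the set $\widehat K$ generated by rotating the null set $K=M_b\setminus v(M)$. Call $z$ *good* if $(0,0,z)\notin\widetilde\Omega$ or $v_1(0+,z)=0$. By (2), almost every $z$ is good.

**Claim.** If $z$ is good and $y\in K$, then $\chi_{\{\zeta>z\}}$ is a.e. constant near $y$.

*Proof.* Choose a convergent sequence $x_n\in M$ with $v(x_n)\to y$. Its limit is not in $M$, because $y\notin v(M)$. It is not on $\partial\widetilde\Omega$, because $u=b$ near that boundary and $y\in M_b$. So the limit is a point of the axis inside $\widetilde\Omega$.

We can therefore choose a rectangle $U=(0,\rho)\times(z_1,z_2)$ such that:

- the closed cylinder it generates lies in $\widetilde\Omega$;
- $z_1$ and $z_2$ are good, and $z\notin(z_1,z_2)$;
- $\overline U$ contains infinitely many $x_n$.

(If the limit has height $z$, take $z$ as one of the endpoints.)

Let $\gamma=\partial U\cap\Pi$. The arc $v(\gamma)$ is simple. Both of its ends leave every compact subset of $\Pi$, since $z_1,z_2$ are good. By the Jordan curve theorem in the one-point compactification of $\Pi$, the set $\Pi\setminus v(\gamma)$ has exactly two components, each with relative boundary $v(\gamma)$.

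The set $M\setminus\overline U$ is connected. Indeed, $M$ is connected, and so is $U'\setminus\overline U$ for a slightly larger rectangle $U'$. Thus each of $v(U)$ and $v(M\setminus\overline U)$ lies in a single component. These components are different, because the open set $v(M)$ contains $v(\gamma)$ and so meets both.

Let $V$ be the component containing $v(U)$. Then $y\in\overline V\cap\Pi$ and $y\notin v(\gamma)$, so $y\in V$. Almost every point of $V\cap M_b$ lies in $v(M)$, and hence in $v(U)$. Thus $z_1<\zeta<z_2$ a.e. near $y$, which proves the claim. ∎

By the claim and the coarea formula,
$$|D\zeta|(\widehat K)=\int_{\mathbb R}|D\chi_{\{\zeta>z\}}|(\widehat K)\,dz=0 .$$
Hence $\mathcal B=\mathcal A_s^r$, and $E=F$ attains its minimum there by (F3). This proves Theorem 1. ∎

## 4. The cost of reaching a singular surface

Let $u\in\mathcal A_s$. For a.e. $z$, define a distribution $T_u(z)$, acting on $g\in C_c^1(\widetilde\Omega_b;\mathbb R^3)$, by
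$$\langle T_u(z),g\rangle=\int_{\widetilde\Omega\cap\{x_3=z\}}g(u)\cdot(\operatorname{cof}Du\,e_3)\,d\mathcal H^2-\int_{\widetilde\Omega\cap\{x_3<z\}}(\operatorname{div}g)(u)J_u\,dx .$$
We call the first term the *flux*. Set
$$R_u(z)=\sup\{s(y):y\in\operatorname{supp}T_u(z)\},\qquad \sup\emptyset=0 .$$
Using countable dense sets of test fields, we see that $R_u$ is measurable.

The function $g\circ u$ vanishes near $\partial\widetilde\Omega$. So, for regular $u$, the divergence identities may be tested with functions of $x_3$. This gives $T_u(z)=0$ for a.e. $z$. Thus $G=E$ on $\mathcal A_s^r$.

**Proposition 6.** $G$ is weakly sequentially lower semicontinuous on $\mathcal A_s$.

*Proof.* Let $u_k\rightharpoonup u$ and fix $\rho,\vartheta>0$. Put
$$f_k(z)=4\pi R_{u_k}(z)^2+\int_{\widetilde\Omega\cap\{x_3=z\}}(\chi_{\{r<\rho\}}+\vartheta)|Du_k|^2\,d\mathcal H^2 .$$
We claim that
$$\liminf_k f_k(z)\ge4\pi R_u(z)^2\quad\text{for a.e. }z. \tag{4}$$

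Fix $z$ such that $u$ and all $u_k$ restrict to $H^1$ maps on the slice and satisfy (1) and (2). We may assume that the lower limit is finite, and pass to a subsequence realizing it. Let $0<a<R_u(z)$, and choose $g$ supported in $\{s>a\}$ with $\langle T_u(z),g\rangle\neq0$.

If $R_{u_k}(z)\ge a$ infinitely often, then $\lim f_k(z)\ge4\pi a^2$. Otherwise $\langle T_{u_k}(z),g\rangle=0$ for large $k$, and we argue as follows.

The volume integrals converge by (F2). For every $\rho'>0$, the fluxes through $\{r>\rho'\}$ also converge. Indeed,
$$\operatorname{cof}Du_k\,e_3=\frac{v_{k,1}}r\,\partial_ru_k\times e_\theta ,$$
and on that part of the slice $u_k\to u$ uniformly, while $\partial_ru_k\rightharpoonup\partial_ru$ in $L^2$ because $f_k(z)$ is bounded.

It follows that $(0,0,z)\in\overline\Omega$. Otherwise $u_k=u$ on the part of the slice near the axis, and we would get $\langle T_u(z),g\rangle=0$.

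Given $a'\in(0,a)$, use (2) to choose $\rho'<\rho$ such that the closed disc of radius $\rho'$ lies in $\widetilde\Omega$ and $v_1(r,z)<a'$ for $r\le\rho'$. The flux of $u$ through this disc is zero. Hence the flux of $u_k$ through it tends to $-\langle T_u(z),g\rangle\ne0$.

So, for large $k$, the function $v_{k,1}(\cdot,z)$ starts from $0$, exceeds $a$ somewhere in $(0,\rho')$, and is below $a'$ at $\rho'$. By (1),
$$f_k(z)\ge2\pi(2a^2-a'^2).$$
Letting $a'\to0$ and then $a\to R_u(z)$ proves (4).

Integrate (4), apply Fatou's lemma and let $\vartheta\to0$. This gives
$$4\pi\int R_u^2\,dz\le\liminf_k\Big(\int_{\widetilde\Omega\cap\{r<\rho\}}|Du_k|^2\,dx+4\pi\int R_{u_k}^2\,dz\Big).$$
The Dirichlet integral over $\{r>\rho\}$ is lower semicontinuous, and so is $\int H(J_u)$, by (F2) and convexity. Adding these terms and letting $\rho\to0$ completes the proof. ∎

Proposition 6 and (F3) show that $F^\sharp$ has weakly sequentially compact sublevel sets and equals $E$ on $\mathcal A_s^r$. This proves Theorem 3, except for its last sentence, which is proved in Section 6.

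## 5. A dipole with a small bubble far from the axis

From now on $(\star)$ fails. We construct a map whose inverse jumps across a thin torus near the circle $\{s=1,\ y_3=0\}$, together with regular approximations of bounded energy.

The maps collapse some meridian arcs to points. The regions between these arcs can then be stacked in the target in a different order. Collapsed cross-sections are used for a different Lavrentiev phenomenon in [10].

### 5.1. The collapsing profile

**Lemma 7.** There is a smooth increasing function $j:(0,1]\to(0,\infty)$ such that
$$\int_0^1\frac{j(a)}a\,da<\infty \tag{5}$$
and, for all $0<c<C$,
$$\sup\Big\{\frac a{j(a)}\big(1+H(J)\big):\ 0<a\le1,\ \ c\,j(a)\le J\le C\,j(a)\Big\}<\infty. \tag{6}$$

*Proof.* Put $d_k=\tau_k-\tau_{k+1}$. By (3), $\sum kd_k<\infty$. Choose $\Lambda_k\uparrow\infty$ with $\sum k\Lambda_kd_k<\infty$, and set
$$\gamma_n=e^{-n}+\sum_{k\ge n}\Lambda_kd_k .$$
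This sequence is strictly decreasing and summable, and $\gamma_n/\tau_n\to\infty$. Choose $j$ smooth and increasing with $j(e^{-2n-2})=\gamma_n$ for large $n$.

For $a\in[e^{-2n-2},e^{-2n}]$ and large $n$, we have $\sqrt a\le\gamma_n\le j(a)\le\gamma_{n-1}$. This gives (5). If $cj(a)\le J\le Cj(a)$ and $n$ is large, then $\tau_n\le J\le t_0$, so $H(J)\le e^n\le a^{-1/2}$. Together with $a/j(a)\le\sqrt a$, this gives (6). ∎

### 5.2. Coordinates

Write $B_\rho$ for the ball of radius $\rho$ about the origin. We use bispherical coordinates $(\xi,\sigma)\in\mathbb R\times(0,\pi)$:
$$r=\lambda\sin\sigma,\qquad z=\lambda\sinh\xi,\qquad \lambda=(\cosh\xi-\cos\sigma)^{-1}.$$
The limits $\xi\to\pm\infty$ are the poles $\pm e_3$. The unit sphere is $\sigma=\pi/2$, the segment $I=[-e_3,e_3]$ is $\sigma=\pi$, and the rest of the axis is $\sigma=0$. The point at infinity is $(\xi,\sigma)=(0,0)$. We have
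$$dx=2\pi\lambda^3\sin\sigma\,d\xi\,d\sigma,\qquad |Du|^2=\frac1{\lambda^2}\Big(|v_\xi|^2+|v_\sigma|^2+\frac{v_1^2}{\sin^2\sigma}\Big),\qquad J_u=\frac{v_1\det(v_\xi,v_\sigma)}{\lambda^3\sin\sigma}. \tag{7}$$

We write $\approx$ for comparability up to positive constants. Since $2\lambda\cosh\xi=1+|x|^2$, we have $\lambda\approx1/\cosh\xi$ on $B_3$. In particular, the weights $\lambda$ and $\lambda^3$ are integrable in $\xi$ there. Put
$$\eta(\xi)=\frac2\pi\int_{-\infty}^\xi\frac{d\xi'}{\cosh^3\xi'} .$$
Then $\eta$ increases from $0$ to $1$, and $\eta'\approx\lambda^3$ on $B_3$.

### 5.3. The map outside the unit ball

Let $\omega(s)=\sqrt{2-s^2}-1$, so that $\omega\approx1-s^2$ on $[0,1]$. Consider the lens
$$\mathsf L=\{s\le1,\ |y_3|\le\omega(s)\}.$$
Choose a smooth $A:[0,\pi/2)\to(0,1]$ with $A'<0$, such that $A=e^{-\sigma}$ near $0$ and
$$\int_0^{A(\sigma)}\frac a{j(a)}\,da=\frac\pi2-\sigma\quad\text{near }\frac\pi2 .$$
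Then $A|A'|\approx j(A)$. Outside $\overline B_1$, define
$$v_1+iv_2=\frac{1+Z}{1-Z},\qquad Z=A(\sigma)\exp\Big(\frac{3\pi i}2\big(\eta(\xi)-\tfrac12\big)\Big). \tag{8}$$

The Möbius map in (8) takes the unit disc onto $\Pi$. It takes the radii of argument $\pm3\pi/4$ onto the graphs of $\pm\omega$. Formula (8) extends smoothly across $\sigma=0$ and commutes with reflection in the axis. It therefore defines a smooth axisymmetric diffeomorphism from $\mathbb R^3\setminus\overline B_1$ onto $\mathbb R^3\setminus\mathsf L$.

As $\sigma\to\pi/2$, we have $v\to(1,0)$. The inverse tends to $e_3$ at the upper face of $\mathsf L$, and to $-e_3$ at the lower face.

On $B_3\setminus\overline B_1$ we have $|1-Z|\approx1$ and $v_1=(1-A^2)/|1-Z|^2\approx\sin\sigma$. By (7), $J\approx j(A)$. Substituting $a=A(\sigma)$ gives
$$d\sigma\approx\frac a{j(a)}\,|da|,\qquad \int A'^2\,d\sigma\approx\int_0^1\frac{j(a)}a\,da .$$
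So the energy on $B_3\setminus B_1$ is finite, by (5)–(7).

### 5.4. The maps inside the unit ball

Fix $\alpha\in(1/2,1)$ and let $0<\varepsilon<1/8$. For $s\in(0,1)$, put
$$\kappa=\omega(s)\,(s-\alpha)_+,\qquad h=2\omega-2\kappa,\qquad p=\min\{1,(s/\varepsilon-1)_+\},\qquad q=\frac{\varepsilon^2}s+\frac{\varepsilon^3}{s^3}.$$
Note that $\omega\le h\le2\omega$, and that $q\le9/8$ for $s\ge\varepsilon$.

Divide the lens into five layers, numbered from bottom to top. Layer $i$ has thickness $h_i$, which is positive on $(\ell_i,1)$ and zero on $(0,\ell_i]$.

| $i$ | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|
| $\ell_i$ | $\varepsilon$ | $\varepsilon$ | $\alpha$ | $\alpha$ | $0$ |
| $h_i$ | $hp(1-q/2)$ | $hpq/4$ | $\kappa$ | $\kappa$ | $h(1-p+pq/4)$ |

The thicknesses add up to $2\omega$. With $Y_i=-\omega+h_1+\dots+h_i$ and $Y_0=-\omega$, layer $i$ is the set $\{Y_{i-1}(s)<y_3<Y_i(s)\}$. On $(\ell_i,1)$, put
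$$a_i(s)=(1-s^2)\Big(1-\frac{\ell_i}s\Big),\qquad m_i(s)=\frac{s\,h_i(s)}{j(a_i(s))},\qquad N=\sum_i\int_{\ell_i}^1m_i\,ds .$$
We show below that the $m_i$ are bounded.

In $B_1$ we use the variable $t=2(\pi-\sigma)/\pi\in(0,1)$. Define a continuous function $S(t)$ that runs monotonically through the five intervals in the order $5,2,1,4,3$:
$$0\xrightarrow{\ 5\ }1\xrightarrow{\ 2\ }\varepsilon\xrightarrow{\ 1\ }1\xrightarrow{\ 4\ }\alpha\xrightarrow{\ 3\ }1 .$$
On the branch labelled $i$, its speed is determined by
$$m_i(S)\,|S'|=2Nt. \tag{9}$$
By the definition of $N$, the five branches fill exactly the interval $0\le t\le1$. The function $S$ increases on odd branches and decreases on even ones. On branch $i$, define
$$v_1=S(t),\qquad v_2=\begin{cases}Y_{i-1}(S)+\eta(\xi)\,h_i(S),& i\text{ odd},\\ Y_i(S)-\eta(\xi)\,h_i(S),& i\text{ even}.\end{cases} \tag{10}$$

Each open branch is mapped bijectively onto its layer. At the junctions of successive branches, and at $t=1$, the map $v$ takes the constant values
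$$(1,0),\qquad(\varepsilon,-\omega(\varepsilon)),\qquad(1,0),\qquad(\alpha,Y_2(\alpha)),\qquad(1,0).$$
So (8) and (10) define an a.e. injective map $u_\varepsilon$ that is continuous away from the poles. Its image fills $\mathbb R^3$ up to a null set.

Define $u_0$ by the same formulas with $p=1$, $q=0$ and $\ell_1=0$. Layers 2 and 5 are then absent, and the order of the branches is $1,4,3$.

**Lemma 8.** The maps $u_\varepsilon$ belong to $H^1(B_3)$, have positive Jacobian a.e., and satisfy
$$\sup_{0\le\varepsilon<1/8}E(u_\varepsilon;B_3)<\infty .$$

*Proof.* Constants may depend on $H$ and $\alpha$, but not on $\varepsilon$. For $\varepsilon=0$, omit everything concerning branches 2 and 5.

*Sizes.* Put $\mu_i=1$ for $i=1,3,4$, and $\mu_i=\min\{1,q\}$ for $i=2,5$. We have $p\approx1-\varepsilon/s$ for $s>\varepsilon$, and $q\approx1$ on $[\varepsilon,2\varepsilon]$. Hence, using (6),
$$h_i\approx a_i\mu_i,\qquad m_i\approx s\mu_i\frac{a_i}{j(a_i)}\lesssim s\mu_i,\qquad \int_0^1s\min\{1,q\}\,ds\lesssim\varepsilon^2. \tag{11}$$
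Since $m_3$ does not depend on $\varepsilon$, it follows that $N\approx1$. Moreover, $m_5\approx s$ on $(0,\varepsilon)$ and $m_1\approx s$ on $(2\varepsilon,1/2)$. Integrating (9) and writing $s=S(t)$, we obtain
$$t\approx s\ \text{ on branches }1,3,4,\qquad t\approx\min\{s,\varepsilon\}\ \text{ on branches }2,5. \tag{12}$$
Since $\varepsilon^2/(sq)=(1+\varepsilon/s^2)^{-1}$, on every branch
$$\frac{t^2}{s\mu_i}\lesssim1,\qquad\text{and}\qquad \frac{t^2}{s\mu_i}\lesssim\frac{s^2}\varepsilon\quad\text{if }s\ge\varepsilon>0. \tag{13}$$
Differentiating $p$ and $q$ gives
$$|Y_i'(s)|\lesssim1+\varepsilon^3s^{-4}\chi_{\{s>\varepsilon\}}. \tag{14}$$

*The Jacobian.* We have $\sin\sigma\approx t$ and $\det(v_\xi,v_\sigma)=\frac2\pi|S'|h_i\eta'>0$. By (7) and (9),
$$J\approx \frac{S|S'|h_i}{t}\approx j(a_i).$$
Also $t\,dt=m_i\,|ds|/(2N)$. So (6) and (11) bound $\int H(J)\,t\,dt$ uniformly in $\xi$ and $\varepsilon$.

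*The Dirichlet integral.* Clearly $|v_\xi|\lesssim1$. On branch $i$, (11) and (12) give
$$\int\frac{v_1^2}{t}\,dt\lesssim\int_{\ell_i}^1\frac{s^3\mu_i}{t^2}\,ds\lesssim1 .$$
By (9), (11), (13) and (14),
$$\int|v_t|^2\,t\,dt\lesssim\int_{\ell_i}^1\big(1+\max_k|Y_k'|^2\big)\frac{t^2}{s\mu_i}\frac{j(a_i)}{a_i}\,ds\lesssim\int_{\ell_i}^1\Big(1+\frac{\varepsilon^5}{s^6}\chi_{\{s>\varepsilon\}}\Big)\frac{j(a_i)}{a_i}\,ds .$$
The weight in parentheses has bounded integral. The function $a_i$ is bounded below outside two regions.

- Near $s=1$, we have $|a_i'|\approx1$ and the weight is bounded.
- If $\ell_i>0$, then on $(\ell_i,(1+c)\ell_i)$, for a small fixed $c$, we have $|a_i'|\approx1/\ell_i$ and the weight is $\lesssim1/\ell_i$.

In both regions, the substitution $a=a_i(s)$ and (5) give a uniform bound. Integrating in $\xi$ with (7) proves the energy bound.

Finally, $u_\varepsilon$ is bounded and continuous off the axis. It is locally Lipschitz off the axis and finitely many surfaces $\sigma=\text{const}$, and its gradient is square integrable. Hence it belongs to $H^1$. ∎

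### 5.5. The inverses

For $\varepsilon=0$, let $\Sigma^-$ and $\Sigma^+$ be the surfaces generated by the graphs of $\omega-2\kappa$ and $\omega$ over $(\alpha,1)$. Put $\Sigma=\Sigma^-\cup\Sigma^+$. The slopes of these graphs are bounded independently of $\alpha$, so
$$0<\mathcal H^2(\Sigma)\le C_0(1-\alpha) \tag{15}$$
with an absolute constant $C_0$.

**Lemma 9.** For $\varepsilon>0$, we have $u_\varepsilon^{-1}\in W^{1,1}_{\rm loc}$. The map $u_0^{-1}$ is in $BV_{\rm loc}$, and its singular derivative consists of a jump between $-e_3$ and $e_3$ across $\Sigma$. Moreover, $R_{u_0}(z)\ge1$ for a.e. $z\in(-1,1)$.

*Proof.* Away from the axis, the inverse is locally Lipschitz in each open layer and outside $\mathsf L$. By change of variables, the integral of $|\nabla u_\varepsilon^{-1}|$ over the image of $B_3$ equals $\int_{B_3}|\operatorname{cof}Du_\varepsilon|$, which is finite. It remains to compare traces on the Lipschitz graphs separating these regions. The axis and finitely many circles may be ignored, since they are $\mathcal H^2$-null.

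By (10), in an odd layer the inverse has trace $-e_3$ on the bottom face and $e_3$ on the top face. In an even layer these are reversed. Just below the lens the trace is $-e_3$, and just above it the trace is $e_3$.

For $\varepsilon>0$, the layers lying over a given $s$ are $(5)$, $(1,2,5)$ or $(1,2,3,4,5)$. In each list the parities alternate, beginning and ending with an odd layer. So all traces match.

For $\varepsilon=0$, the lists are $(1)$ for $s<\alpha$ and $(1,3,4)$ for $s>\alpha$. The traces disagree exactly between layers 1 and 3, and above layer 4. These interfaces are $\Sigma^-$ and $\Sigma^+$.

Now let $|z|<1$ and $y_*\in\Sigma^+$. The image under $u_0$ of $\overline B_3\cap\{x_3=z\}$ is compact and does not contain $y_*$. So the flux vanishes for all $g$ supported in a small ball about $y_*$. In that ball, $u_0^{-1}$ is close to $-e_3$ below $\Sigma^+$ and close to $e_3$ above it. With $\nu$ the upward normal, the divergence theorem gives
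$$\langle T_{u_0}(z),g\rangle=-\int_{\Sigma^+}g\cdot\nu\,d\mathcal H^2 .$$
Thus $\Sigma^+\subset\operatorname{supp}T_{u_0}(z)$, and $R_{u_0}(z)\ge1$. ∎

### 5.6. Convergence

Let $\Gamma$ be the union of the four surfaces $t=\text{const}$, including the poles, on which the function $S$ of $u_0$ equals $\alpha$ or $1$. One of them is the unit sphere. Put $W=B_1\setminus(\Gamma\cup I)$. Its meridian section consists of four open topological discs.

The map $u_0$ is a smooth embedding of $\mathbb R^3\setminus\Gamma$. This includes the interior of $I$. Indeed, near $t=0$,
$$Nt^2=\int_0^S\frac{2s\,\omega(s)}{j(1-s^2)}\,ds ,$$
so $S$ extends to a smooth odd function with $S'(0)>0$, and $v_2$ extends to a smooth even function of $t$.

As $\varepsilon\to0$, the integrals of $m_2$ and $m_5$ tend to zero by (11). For $i=1,3,4$, the functions $m_i$, $h_i$, $Y_i$ and $Y_{i-1}$ converge boundedly to those of $u_0$. The convergence is smooth on compact subsets of $(0,\alpha)\cup(\alpha,1)$. By (9), (10) and Lemma 8,
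$$u_\varepsilon\to u_0\ \text{ in }C^1_{\rm loc}(W),\qquad u_\varepsilon\rightharpoonup u_0\ \text{ in }H^1(B_3). \tag{16}$$

**Lemma 10.** Let $X\subset W$ be compact and axisymmetric. For small $\varepsilon>0$ there are axisymmetric a.e. injective maps $\tilde u_\varepsilon\rightharpoonup u_0$ with bounded energy on $B_3$, positive Jacobian, the same image as $u_\varepsilon$, and Sobolev inverse, such that $\tilde u_\varepsilon=u_0$ on $X$ and outside $B_1$.

*Proof.* Take an axisymmetric cutoff $\chi\in C_c^\infty(W)$ equal to $1$ on $X$. By (16), $u_\varepsilon^{-1}\circ u_0\to\mathrm{id}$ in $C^1$ near $\operatorname{supp}\chi$. So, for small $\varepsilon$,
$$\Phi_\varepsilon=\mathrm{id}+\chi\,(u_\varepsilon^{-1}\circ u_0-\mathrm{id})$$
is an axisymmetric diffeomorphism, and it tends to the identity in $C^1$. Put $\tilde u_\varepsilon=u_\varepsilon\circ\Phi_\varepsilon$. This map equals $u_\varepsilon$ outside $\operatorname{supp}\chi$. On $\operatorname{supp}\chi$ it converges in $C^1$ to the embedding $u_0$. All the assertions follow. ∎

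## 6. Proof of Theorem 2

As in [4], we use the singular map itself as boundary datum outside a small set. We first check that this gives smooth data.

**Lemma 11.** Let $\rho>1$. Let $X\subset B_1\setminus\Gamma$ be a finite disjoint union of smooth closed solid tori of revolution and at most one smooth closed axisymmetric topological ball. Then there is a smooth axisymmetric orientation-preserving diffeomorphism of $\mathbb R^3$ that equals $u_0$ on $X$ and outside $B_\rho$.

*Proof.* This is the disc theorem with a reflection symmetry. Extend the meridian map to $r<0$ by reflection, and compactify the plane to a sphere. The prescribed set becomes a finite union of disjoint closed discs. One is centred at infinity, at most one other meets the axis, and the rest form mirror pairs. On these discs, $v$ is a smooth embedding that preserves orientation and each side of the axis. By (8), it fixes infinity and is a local diffeomorphism there.

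Shrink the discs in equivariant charts and linearize at their centres. This deforms both $v$ and the inclusion, through equivariant embeddings, into embeddings that are affine in charts and have small images.

Any two such embeddings are equivariantly isotopic. The centres can be moved within the half-plane or along the axis. The linear parts lie in a connected group: $GL^+(2)$ off the axis, and the positive diagonal matrices on it.

Now apply the isotopy extension theorem [11, Ch. 8], averaging the extending vector field with its reflection. We obtain an equivariant diffeomorphism of the sphere extending $v$. Its first component is odd in $r$ and its second is even, so it generates a smooth diffeomorphism of $\mathbb R^3$. ∎

Let $b_*$ be given by Lemma 11 with $\rho=2$ and $X=\emptyset$. Since (8) does not involve $\alpha$, we may take $b_*$ independent of $\alpha$.

### Part (a), and the last assertion of Theorem 3

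By (15), we can choose $\alpha$ with $4\mathcal H^2(\Sigma)<\delta/2$. Exhaust $W$ by increasing compact sets $X_k$, each a union of four smooth solid tori of revolution. Put
$$\widetilde\Omega=B_3,\qquad\Omega_k=B_{1+1/k}\setminus X_k .$$
The domains $\Omega_k$ are smooth and connected, and $|\Omega_k|\to0$. Lemma 11 gives smooth diffeomorphisms $b_k$ equal to $u_0$ outside $\Omega_k$.

For each $k$, raise the energy bound so that $u_0$ and the maps of Lemma 10, with $X=X_k$, are admissible. The latter are regular by (F4). Thus $u_0\in\overline{\mathcal A_s^r}$ for the data $(\Omega_k,B_3,b_k)$. By Lemma 9,
$$F(u_0)=E(u_0;\Omega_k)+4\mathcal H^2(\Sigma)<\delta\qquad\text{for large }k.$$

We claim that, for large $k$, every $w\in\mathcal A_s$ for these data satisfies $G(w)\ge8\pi-\delta/2$. If not, then along a subsequence there are admissible $w_k$ with
$$E(w_k;\Omega_k)+4\pi\int R_{w_k}^2\,dz<8\pi-\frac\delta2 .$$
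Since $w_k=u_0$ outside $\Omega_k$, it follows that
$$E(w_k;B_2)+4\pi\int R_{w_k}^2\,dz<E(u_0;B_2)+8\pi-\frac\delta2. \tag{17}$$
All the $w_k$ belong to $\mathcal A_s$ for the fixed data $(B_2,B_3,b_*)$, once its energy bound is raised. Also $w_k\rightharpoonup u_0$, because $|\Omega_k|\to0$. By Proposition 6 and Lemma 9, the lower limit of the left side of (17) is at least $E(u_0;B_2)+8\pi$. This contradiction proves the claim.

Therefore, for large $k$,
$$\inf_{\mathcal A_s^r}E\ \ge\ \min_{\mathcal B}F^\sharp\ \ge\ 8\pi-\frac\delta2 .\qquad∎$$

### Part (b)

Choose $P(x)=x_0+\rho x$, with $x_0$ on the axis and $P(B_3)\Subset\Omega$. Put $\Psi=b\circ P\circ b_*^{-1}$, and define
$$w_\varepsilon=\Psi\circ u_\varepsilon\circ P^{-1}\ \text{ in }P(B_3),\qquad w_\varepsilon=b\ \text{ elsewhere}.$$
The two formulas agree on $P(B_3\setminus B_2)$.

These compositions change gradients and Jacobians by bounded factors. Since (6) allows arbitrary constants, the energies of the $w_\varepsilon$ are bounded. After raising the energy bound, $w_\varepsilon\in\mathcal A_s^r$ for $\varepsilon>0$, and $w_0\in\overline{\mathcal A_s^r}$.

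The diffeomorphism $\Psi$ does not depend on $\alpha$. By (15),
$$F(w_0)-E(w_0)\le C(1-\alpha)$$
with $C$ independent of $\alpha$. Let $c>0$ be the radius of the image under $\Psi$ of the circle $\{s=1,\ y_3=0\}$. The proof of Lemma 9 gives $R_{w_0}\ge c$ on an interval of length $2\rho$. Hence
$$E_{\rm rel}(w_0)\ge G(w_0)\ge E(w_0)+8\pi\rho c^2 .$$
For $\alpha$ close to $1$, this exceeds $F(w_0)$. ∎

### Part (c)

Fix any $\alpha$. Exhaust $B_1\setminus\Gamma$ by compact sets $X_k'$, each consisting of three solid tori and one ball as in Lemma 11. Put $\Omega_k'=B_{1+1/k}\setminus X_k'$. These smooth domains shrink to $\Gamma$.

Take $\widetilde\Omega=B_3$ and boundary data from Lemma 11, with the energy bound raised so that $u_0\in\mathcal B$. For these data,
$$F(u_0)\to4\mathcal H^2(\Sigma)\qquad\text{as }k\to\infty. \tag{18}$$

The meridian of each of the four surfaces $\sigma=\sigma_i$ in $\Gamma$ is a circular arc from $-e_3$ to $e_3$, of length greater than $2$. So there are smooth functions $f_i(\xi)$, equal to $\pm1$ for large $\pm\xi$, whose slope with respect to arclength on that arc is less than $1$ in absolute value.

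Take a smooth partition of unity $\chi_i(\sigma)$ on $[0,\pi]$, constant near $0$ and near $\pi$, with $\chi_i=1$ near $\sigma_i$. Let $\phi\in C_c^\infty(B_3)$ equal $\sum_i\chi_i(\sigma)f_i(\xi)$ on $B_2$. Then $\phi=\pm1$ near $\pm e_3$, and $|\nabla\phi|<1$ on $\Gamma$. Hence there is $\vartheta\in(0,1)$ with $|\nabla\phi|\le\vartheta$ on $\Omega_k'$ for all large $k$.

The function $\phi\circ u_0^{-1}$ has a jump of size $2$ across $\Sigma$. By (F4), we can fix $g$ with $|g|\le1$ and
$$\mathcal E_{u_0}(\phi,g)>2\vartheta\,\mathcal H^2(\Sigma).$$

Let $w_k$ be regular maps, not necessarily axisymmetric, that equal $u_0$ outside $\Omega_k'$ and have $E(w_k;\Omega_k')$ bounded. Then $\mathcal E_{w_k}(\phi,g)=0$, and its integrand agrees with that of $\mathcal E_{u_0}(\phi,g)$ outside $\Omega_k'$. Since $|\Omega_k'|\to0$ and $H$ is superlinear, $\int_{\Omega_k'}J_{w_k}\to0$.

For every matrix $Q$ and unit vector $e$, we have $|(\operatorname{cof}Q)e|\le|Q|^2/2$. Subtracting the two integrals therefore gives
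$$\mathcal E_{u_0}(\phi,g)\le\int_{\Omega_k'}|\operatorname{cof}Dw_k\,\nabla\phi|\,dx+o(1)\le\frac\vartheta2E(w_k;\Omega_k')+o(1).$$
So the lower limit of the regular infima is at least $2\mathcal E_{u_0}(\phi,g)/\vartheta$, which exceeds $4\mathcal H^2(\Sigma)$. By (18), the asserted gap holds for large $k$.

Finally, $u_0$ belongs to the admissible class of [3], and the functional $E+2\|D^su^{-1}\|$ used there equals $F$ at $u_0$. That functional equals $E$ on regular maps, so none of its minimizers is regular. ∎

### Proof of the Corollary

Under $(\star)$, all four statements follow from Theorem 1 and (F3). If $(\star)$ fails, take the data of Theorem 2(a) with $\delta=1$. Then $u_0\in\overline{\mathcal A_s^r}\setminus\mathcal A_s^r$, and
$$\min_{\mathcal B}F\le F(u_0)<\inf_{\mathcal A_s^r}E\le E_{\rm rel}(u_0).$$
So all four statements fail. ∎
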